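# Kleinian gaskets and carpets are not quasiconformally equivalent to Julia sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no Julia set of a rational map is quasiconformally equivalent to a gasket or carpet limit set of a finitely generated Kleinian group. This settles the gasket case of a conjecture of Lodge, Lyubich, Merenkov and Mukherjee. There is no hypothesis on the rational map, and the group need not be geometrically finite. In the opposite direction, we show that the Julia set of Halley's method for $z^n-1$, $n\ge3$, is quasiconformally equivalent to the limit set of a convex cocompact Kleinian group.

## 1. Introduction

Rational maps have degree at least 2. Two compact sets are *equivalent* if a quasiconformal homeomorphism of $\widehat{\mathbb C}$ carries one onto the other.

A *gasket* is a nowhere dense compact set whose complementary components are Jordan domains, such that two closures share at most one point, no three share a point, and the contact graph is connected. He, Xiao and Yang [HXY] showed that gasket Julia sets occur far beyond the geometrically finite setting, for instance with Siegel disks, with Cremer points, and with positive area. A main problem in the quasiconformal geometry of these sets is whether they can be told apart from Kleinian gaskets.

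It was conjectured in [LLMM] that a connected Julia set, not homeomorphic to a circle or a sphere, is never equivalent to a limit set. The following was known.

* **Carpets.** Merenkov [Me1] proved the conjecture for carpet boundaries of torsion-free hyperbolic groups. For carpets it also holds when the map is postcritically finite [BLM] or semi-hyperbolic [QYZ]. See [Me2] for a local version.
* **Gaskets.** Luo and Zhang [LZ] proved it for geometrically finite groups in two cases: when the contact graph is not bipartite, as for the Apollonian gasket, and when the map is quadratic. Gao, Yang and Zeng [GYZ] treated postcritically finite McMullen maps.
* **No local or topological obstruction.** A gasket Julia set can be homeomorphic to a limit set [LLMM]. It can also be locally quasiconformally equivalent to one [LN].
* **A counterexample.** Luo, Mj and Mukherjee [LMM] showed that the parabolic Julia set $J(z^2-\frac34)$ is equivalent to a limit set. They expect the conjecture to remain true for gaskets, as do Luo and Zhang.

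We confirm this expectation.

**Theorem A.** *Let $\Gamma$ be a finitely generated Kleinian group with nonempty domain of discontinuity $\Omega$. Suppose that the components of $\Omega$ are Jordan domains, and that the closures of any two share at most one point. Then the limit set of $\Gamma$ is not equivalent to the Julia set of any rational map.*

This covers gaskets, carpets, and the intermediate sets with disconnected contact graph. In particular it covers every geometrically finite acylindrical group of infinite covolume.

The hypothesis on the closures cannot be removed, even when there are no parabolic points.

**Theorem B.** *For every $n\ge3$, the Julia set of Halley's method for $z^n-1$,*
$$f_n(z)=z\,\frac{(n-1)z^n+(n+1)}{(n+1)z^n+(n-1)},$$
*is equivalent to the limit set of a convex cocompact Kleinian group. This limit set is connected, is not a Jordan curve, and all its complementary components are quasidisks.*

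The maps $f_n$ are hyperbolic. Haïssinsky and Luo [HL] discuss a universality conjecture that predicts equivalences between limit sets and Julia sets. I know of no earlier counterexample to the conjecture of [LLMM] in which both systems are hyperbolic.

The definition of gasket in [HXY] allows two closures to share up to $N$ points. Theorem A treats $N=1$, while in Theorem B some closures share a Cantor set. Finite $N\ge2$ is not settled here.

**Outline of the proof of Theorem A.** We transport the rational map to a round model of the limit set and show that it becomes piecewise Möbius. The rescaling argument for this is in the spirit of [S, Me1]. As in [LZ], iteration collapses every cycle of the contact graph onto a single edge. This forces the stabilizers of the disks to be triangle groups with coprime orders. Euler's formula, applied to the contacts where the Möbius pieces change, then produces a 4-cycle. Finally, we show that suitable 4-cycles can never collapse.

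Besides classical results on rational maps, Kleinian groups and quasiconformal maps, we use three theorems.

* **(R)** [BKM] Let $\Lambda$ have zero area and be the complement of at least three disjoint open round disks. A quasiconformal map of $\widehat{\mathbb C}$ preserving $\Lambda$ agrees on $\Lambda$ with a Möbius map.
* **(U)** [N, Theorem 1.1] Consider a family of at least two disjoint Jordan domains with distinct boundaries. Suppose that, for some $K$, every pair can be mapped to round disks by a $K$-quasiconformal map of $\widehat{\mathbb C}$. Then a single quasiconformal map takes all of them to round disks.
* **(Z)** [A, CG, Ca] The limit set of a finitely generated Kleinian group is the whole sphere or has zero area.

## 2. Round packings

Distances are spherical unless stated otherwise, and Möbius maps preserve orientation.

Let $\Lambda$ be a set of zero area whose complement is a union of at least three disjoint open round disks. We call these *the disks*, and their boundaries *the circles*. Let $G$ be the group of all Möbius maps preserving $\Lambda$. Only finitely many disks have diameter above any given positive number, and no point lies on three circles.

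**(P1)** *A Möbius map preserving each of three disks is the identity.* Indeed, a map preserving two disks is conjugate to a rotation of the annulus, or a translation of the strip, between them. If it is nontrivial, it preserves no third disk. In particular, $G$ is discrete.

Call $\Lambda$ a *Kleinian packing* if $G$ has finitely many orbits of disks and the stabilizer $G_x$ of each disk $x$ is a lattice in $\operatorname{Aut}(x)$. The *contact graph* has the disks as vertices and the tangencies as edges.

**(P2)** *In a Kleinian packing, the tangency point $p$ of an edge $e=xy$ is a cusp of $G_x$, and $G_e:=G_x\cap G_y$ is its infinite cyclic stabilizer in $G_x$.* Indeed, $y$ is a horoball in $\widehat{\mathbb C}\setminus\overline x$ whose $G_x$-translates are equal or disjoint. Such a horoball cannot be based at a conical limit point. The stabilizer of $p$ in $G_x$ preserves $y$, the only other disk at $p$.

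**Proposition 1.** *The limit set in Theorem A is equivalent to a Kleinian packing.*

For geometrically finite groups this is due to Thurston and McMullen [Mc], and (U) is not needed.

*Proof.* By the Ahlfors finiteness theorem there are finitely many orbits of components $U$ of $\Omega$, and each stabilizer $\Gamma_U$ is finitely generated with limit set $\partial U$. Since $\partial U$ is a Jordan curve, $\Gamma_U$ is quasi-Fuchsian. Hence the components are uniform quasidisks. There are infinitely many, since finitely many of their closures cannot cover the sphere.

To verify the hypothesis of (U), it suffices to fix $U$ and treat the pairs $(U,V)$ uniformly in $V$. After a quasiconformal change of coordinates, $U$ is round and $\Gamma_U$ is a Fuchsian lattice. It permutes the other components, which lie in $U^*=\widehat{\mathbb C}\setminus\overline U$. Give $U^*$ its hyperbolic metric.

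Suppose $V$ has hyperbolic diameter at most 1. Normalize so that $U^*=\mathbb D$ and $0\in V$. Then $U$ and $V$ are uniform quasidisks a definite distance apart, so they can be made round with uniform dilatation [B, Theorem 1.1].

Every other $V$, being a uniform quasidisk, contains a hyperbolic ball of a fixed radius. Only finitely many $\Gamma_U$-orbits of components can contain such a ball centred over a given compact part of $U^*/\Gamma_U$. If the ball is far out in a cusp, it meets its translate by the cusp generator, so $V$ is invariant under that generator. Normalize the generator to $z+1$ and $U$ to the lower half-plane. Then the invariant Jordan domain $V$ contains an upper half-plane, so there is at most one such $V$ at each cusp.

Thus only finitely many orbits of pairs remain, and we may treat them one at a time. Two quasidisks with disjoint closures can be made round. If the closures touch, we use Maskit's theorem [Ma] that $\Gamma_U\cap\Gamma_V$ has limit set $\partial U\cap\partial V$. It gives a parabolic preserving both domains, say $z+1$. Under $e^{2\pi iz}$ they project to punctured quasidisks about $0$ and $\infty$ with disjoint closures. Map these quasiconformally to round disks centred at $0$ and $\infty$, fixing those two points, and lift.

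Now (U) gives a round model $\Lambda$, which has zero area by (Z). By (R), the transported action of $\Gamma$ on $\Lambda$ is by Möbius maps. So $G$ has finitely many orbits of disks. Each discrete group $G_x$ contains a finitely generated subgroup with limit set $\partial x$, and is therefore a lattice. ∎

## 3. The dynamics is piecewise Möbius

In Sections 3–5 we assume, for a contradiction, that $\Lambda=\varphi(J(f))$ is a Kleinian packing, with $f$ rational and $\varphi$ quasiconformal. Put $F=\varphi f\varphi^{-1}$. It maps each disk $x$ properly onto a disk $F(x)$. By Sullivan's theorem and the finiteness of the set of periodic Fatou components, we may pass to an iterate so that every disk is eventually mapped to a fixed disk.

Let $\mathrm{Crit}$ be the set of branch points of $F$, and let $C=\mathrm{Crit}\cap\Lambda$. The next lemma is essentially in [LZ].

**Lemma 2.** *No point of $C$ lies on a circle, and $F$ maps edges of the contact graph to edges.*

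*Proof.* Let $F$ have local degree $k$ at $c\in\partial x$. Near $c$, the preimage of $F(x)$ consists of $k$ sectors. They lie in distinct disks, because a disk meets a small ball about $c$ in a connected set. So if $k>1$, then $k=2$ and $c$ is the tangency point of two disks $x,y$ with $F(x)=F(y)$.

The exterior of $F(x)$ contains, for all small $r$, a ball of radius comparable to $r$ inside $B(F(c),r)$. This property is preserved by quasiconformal maps and by pullback under nonconstant holomorphic germs. It fails at $c$ for the complement of $x\cup y$. Hence $k=1$. There is then only one sector, so tangent disks have distinct, tangent images. ∎

Call a disk $x$ *$\varepsilon$-small* if $\operatorname{diam}x\le\varepsilon\operatorname{dist}(x,\mathrm{Crit})$.

**Lemma 3.** *There is $\varepsilon\in(0,1)$ such that $F$ agrees with an element of $G$ on the boundary of each $\varepsilon$-small disk.*

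*Proof.* It suffices to treat the orbit of one disk $x_0$. Let $A\ni\mathrm{id}$ be a finite symmetric generating set of $G_{x_0}$. Let $\mathcal S_0$ be a set of three disks, and put $\mathcal S=A\mathcal S_0$.

*Claim.* If $\varepsilon$ is small enough, $g\in G$, and $gx_0$ is $\varepsilon$-small, then there is $h_g\in G$ with $F(gy)=h_g(gy)$ for all disks $y\in\mathcal S$.

Suppose the claim fails for $g_n$, where $g_nx_0$ is $1/n$-small. We pass to subsequences freely.

There is $\delta>0$ such that $F$ is injective on every ball $B(z,\delta\operatorname{dist}(z,\mathrm{Crit}))$. This holds for $f$ by its local normal forms and compactness, and passes to $F$ by quasisymmetry. So $Fg_n$ is injective outside a round disk that is separated from $x_0$ by an annulus of modulus tending to infinity. These round disks shrink to a point $b$.

Choose Möbius maps $B_n$ so that $B_nFg_n$ fixes three given points other than $b$. Then $B_nFg_n$ converges, locally uniformly off $b$, to a quasiconformal homeomorphism $\Psi$ of $\widehat{\mathbb C}$. For each disk $y$, the round disks $B_nF(g_ny)$ converge to $\Psi(y)$. To see this, follow three boundary points and one interior point of $y$, all different from $b$.

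Next we replace $B_n$ by elements of $G$. Choose a convergent sequence of points $o_n\in\mathbb H^3$ on the planes spanning the circles $\partial B_nF(g_nx_0)$. The points $B_n^{-1}o_n$ lie on planes spanning circles of $\Lambda$. Modulo $G$, these planes form finitely many orbifolds of finite area.

Suppose the points $B_n^{-1}o_n$ went out a cusp. Then parabolics $\pi_n\in G$ would move them by distances tending to zero, so $B_n\pi_nB_n^{-1}\to\mathrm{id}$. These maps permute the disks of $B_n\Lambda$, three of which converge to nondegenerate disks. For large $n$ they would preserve each of those three, contradicting (P1).

So there are $k_n\in G$ with $k_nB_n^{-1}o_n$ bounded, and $k_nB_n^{-1}$ converges to a Möbius map $M$. For each disk $y$, the disks $k_nF(g_ny)$ of $\Lambda$ converge to $M\Psi(y)$, and hence eventually equal it. Thus $M\Psi$ sends disks of $\Lambda$ to disks of $\Lambda$. Their images have dense union, so $M\Psi(\Lambda)=\Lambda$. By (R), $M\Psi$ agrees on $\Lambda$ with some $k\in G$. For large $n$ we get $F(g_ny)=k_n^{-1}k(y)$ for all $y\in\mathcal S$. This contradiction proves the claim.

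Now let $x=gx_0$ be $\varepsilon$-small. For $\gamma\in G_{x_0}$ and $a\in A$, the maps $h_{g\gamma}$ and $h_{g\gamma a}$ agree on the three disks $g\gamma a\mathcal S_0$. By (P1), all the $h_{g\gamma}$ equal a single $h$. Take $y\in\mathcal S_0\setminus\{x_0\}$. Every point of $\partial x$ is a limit of shrinking disks $g\gamma y$, and each of these has the same image under $F$ and $h$. Hence $F=h$ on $\partial x$. ∎

Fix this $\varepsilon$, and call the other disks *large*. Large disks accumulate only at $C$. So the union $Z$ of $C$ and the closed large disks is compact.

**Lemma 4.** *For each component $O$ of $\widehat{\mathbb C}\setminus Z$, the map $F$ agrees on $\Lambda\cap O$ with a single element of $G$.*

*Proof.* For a small disk $x$, let $h_x$ be given by Lemma 3. Define $\Theta=(F|_x)^{-1}h_x$ on each small disk $x$, and $\Theta=\mathrm{id}$ elsewhere. Making only finitely many of these modifications gives uniformly quasiconformal homeomorphisms, since circles are removable. They converge uniformly to $\Theta$, so $\Theta$ is quasiconformal.

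The quasiregular map $F\Theta$ equals $F$ on $\Lambda$ and is conformal on each small disk. Since $\Lambda$ has zero area, $F\Theta$ is holomorphic on $O$. The set $O$ contains a small disk $x$, so $F\Theta=h_x$ on $O$ by the identity theorem. ∎

Given an edge $e=xy$, choose a coordinate in which $x,y$ are horizontal half-planes and $G_e=\langle z+1\rangle$. We call the far left and far right ends of the strip between them the two *horns* of $e$. They avoid $Z$. So on the part of $\Lambda$ in the closed left and right horns, $F$ agrees with elements $h_-$ and $h_+$ of $G$ respectively. Both send $x$ to $F(x)$ and $y$ to $F(y)$. Hence
$$h_+(z)=h_-(z+t(e))\qquad\text{for some }t(e)\in\mathbb Z.$$
The coordinate is unique up to $z\mapsto\pm z+c$, and $t(e)$ does not depend on the choice. Call $e$ *broken* if $t(e)\ne0$.

If $x$ or $y$ is small, both horns lie in the same component $O$. So broken edges join large disks, and each vertex has only finitely many of them. By Lemma 4, $F|_{\partial x}$ is piecewise in $G$. The piece changes exactly at the broken edges $e$ at $x$, and it changes by right multiplication by a nontrivial element of $G_e$.

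**Lemma 5.** *(a) A vertex with a broken edge has at least three.*

*(b) If $F$ is injective on $\partial x$ and $t(e)\ge0$ for all edges $e$ at $x$, then $x$ has no broken edge.*

*Proof.* Going once around $\partial x$ gives a relation $\pi_1\cdots\pi_r=\mathrm{id}$ among parabolics with distinct fixed points, one for each broken edge. This is impossible for $r=1,2$, which proves (a).

For (b), lift to the universal cover of $\partial x$, choosing the lift of each $\pi_i$ that has fixed points. Since $F|_{\partial x}$ has degree one, the product of these lifts is the identity. By the sign assumption they all move points in the same direction, so $r=0$. ∎

## 4. An invariant component of the contact graph

The second assertion of the next lemma was proved for gaskets in [LZ].

**Lemma 6.** *Some $F$-invariant component $\mathcal G$ of the contact graph contains a broken edge. It contains an edge $e_0$ with fixed endpoints to which every edge of $\mathcal G$ is eventually mapped.*

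*Proof.* Let $x$ be any fixed disk. A quasiconformal map $x\to\mathbb D$ conjugates $F$ to a Blaschke product $B\neq\mathrm{id}$. The conjugacy extends to a bi-Hölder map of the closures.

If $x$ had no broken edge, then $F|_{\partial x}$ would belong to $G_x$. Then $B$ would have degree one, so $\varphi^{-1}(x)$ would be a Siegel disk. But no element of a discrete group acts on $\partial x$ as a topological irrational rotation. So $x$ has a broken edge. Let $\mathcal G$ be the component of one fixed disk.

Suppose $e=xy$ has both endpoints fixed. Then $h_\pm\in G_e$, so $F$ is a translation on each end of the line $\partial x$. No nonconstant backward orbit on $\partial x$ can therefore approach the tangency point exponentially fast. The corresponding fixed point of $B$ is thus not repelling, so it is the Denjoy–Wolff point. Consequently $x$ lies on at most one edge with fixed endpoints.

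Any two edges of $\mathcal G$ lie in a finite connected subgraph. A high iterate of $F$ maps this subgraph onto a connected graph with all vertices fixed. By the previous paragraph, that graph is a single edge. ∎

Colour the vertices of $\mathcal G$ black or white according to the endpoint of $e_0$ they eventually reach. Then $\mathcal G$ is bipartite and $F$ preserves colours. Let $H\subset G$ be the subgroup preserving $\mathcal G$ and its colouring. It contains $G_x$ for every vertex $x$ of $\mathcal G$. For each edge $e$, the element $h_+$ lies in $H$ and sends $e$ to $F(e)$. Hence **$H$ acts transitively on the edges of $\mathcal G$.** From now on, all vertices and edges belong to $\mathcal G$.

**Lemma 7.** *Each $G_x$ is a triangle group of signature $(a,b,\infty)$, where $2\le a<b<\infty$ and $\gcd(a,b)=1$. The pair $(a,b)$ depends only on the colour of $x$.*

*Proof.* By transitivity we may take $x$ to be an endpoint of $e_0$. Let $N$ be the normal subgroup of $G_x$ generated by the groups $G_e$, for $e$ at $x$. All pieces of $F|_{\partial x}$ lie in one coset $hN$ with $h\in G_x$. So $F$ acts on the $N$-orbits of edges at $x$ as $h$ does, and in particular injectively. Since all these edges eventually reach $e_0$, they form a single $N$-orbit. As $N$ contains the edge stabilizers, $N=G_x$.

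The edges at $x$ correspond to one cusp of $x/G_x$. The group $G_x/N$ is the orbifold fundamental group obtained by filling in this cusp. Since it is trivial, the genus is zero and there are at most two other cusps or cone points. Hyperbolicity requires at least two. If their orders are $a,b\le\infty$, then $G_x/N$ is cyclic of order $\gcd(a,b)$, where $\gcd(a,\infty)=a$. So $a,b$ are finite and coprime. ∎

The next lemma deals with critical points in the Julia set.

**Lemma 8.** *The graph $\mathcal G$ has only finitely many broken edges, and it contains a 4-cycle.*

*Proof.* We first show that $\mathcal G$ is not a tree. If it were, then by Lemma 5(a) the broken edges would contain infinitely many disjoint infinite paths. Each path is a chain of distinct large disks, so it converges to a point of $C$. Infinitely many paths converge to the same point $c$.

Take any number of these paths. For small $r$, each contains a disk $x$ whose closure meets $\partial B(c,r)$. Such a large disk satisfies $\operatorname{diam}x>\varepsilon(r-\operatorname{diam}x)$, so $\operatorname{diam}x>\varepsilon r/2$. The number of disjoint disks with these two properties is bounded in terms of $\varepsilon$. This is a contradiction.

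Let $L$ be the length of a shortest cycle in $\mathcal G$. Let $\mathcal C(e)$ be the set of $L$-cycles through the edge $e$. It is nonempty by transitivity. In the coordinate of $e$, such a cycle is a chain of $L-2$ disks crossing the strip.

The group $G_e$ acts freely on $\mathcal C(e)$, with finitely many orbits. Otherwise infinitely many chains would lie in a bounded region. Along a subsequence, each of the $L-2$ disks would be constant or shrink to a point. At least one would shrink, and at least one would not, because the strip has positive width. The constant disks and the endpoints of $e$ would then form a shorter cycle.

Suppose that $F$ is injective on every circle within graph distance $L$ of $e$. It then sends each cycle in $\mathcal C(e)$ to a closed walk of length $L$ without backtracking, which must be a cycle. By uniqueness of path lifting, the resulting map $\mathcal C(e)\to\mathcal C(F(e))$ is injective. So $h_-^{-1}F$ is an injection of $\mathcal C(e)\cong\mathbb Z\times\{1,\dots,m\}$ into itself. It is the identity far to the left and the shift by $t(e)$ far to the right. Counting the elements in a long window gives $t(e)\ge0$.

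Now let $c\in C$. By Lemma 2, $c$ lies on no circle. Hence the disks meeting $B(c,r)$ lie in an arbitrarily small neighbourhood of $c$ when $r$ is small. By induction, the same holds for all disks within graph distance $L+1$ of them. The map $F$ fails to be injective on only finitely many circles. So, for small $r$, the previous paragraph and Lemma 5(b) show that no vertex meeting $B(c,r)$ has a broken edge. Since large disks accumulate only at $C$, there are only finitely many broken edges.

These edges form a nonempty finite simple planar bipartite graph of minimum degree at least 3. If it had no 4-cycle, Euler's formula would give average degree less than 3. ∎

## 5. Squares cannot collapse

Let $Q$ be a 4-cycle and $x$ one of its vertices. The *corner* of $Q$ at $x$ is the hyperbolic geodesic in $x$ joining the two tangency points of $Q$ on $\partial x$. The four corners form a Jordan curve, whose complementary domains are the *sides* of $Q$. Each vertex not on $Q$ lies in one side, and no edge joins the two sides. Since $\mathcal G$ is bipartite, $Q$ has no chord.

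Call $Q$ a *square* if no 4-cycle has vertices in both sides of $Q$. Equivalently, neither pair of opposite vertices of $Q$ has common neighbours in both sides. The group $H$ permutes the squares. A corner of a square is not crossed by the corner of any 4-cycle.

Two vertices $x,x'$ of the same colour have disjoint closures, so they have finitely many common neighbours. List these as $y_1,\dots,y_n$ in cyclic order around $x$. If $n\ge3$, the paths $xy_ix'$ cut the sphere into $n$ lunes. Only one lune borders both $y_i$ and $y_{i+1}$, and therefore
$$(x,y_i,x',y_{i+1})\ \text{ is a square for each } i \bmod n. \tag{1}$$
If no two vertices have three common neighbours, then every 4-cycle is a square. In either case squares exist, by Lemma 8.

**Lemma 9.** *Let $G_x$ have signature $(a,b,\infty)$. The corners of squares at $x$ cut $x$ into a locally finite family of regular ideal polygons, called tiles. The stabilizer of a tile rotates it transitively on its vertices.*

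* *If $a\ge3$, each corner separates an $a$-gon from a $b$-gon.*
* *If $a=2$, all tiles are $b$-gons, and $G_x$ is transitive on oriented corners.*

*Proof.* By transitivity there is a corner $\ell$ of a square at $x$. It crosses none of its translates. So its image in $x/G_x$ is either a simple loop at the cusp, or a simple arc from the cusp to a cone point of order 2.

A loop bounds two monogons. Each has positive area, so each contains one cone point, of order at least 3. An arc leaves one monogon, containing the cone point of order $b$. Lifting gives the stated tiling by the translates of $\ell$.

Any other corner of a square would be a diagonal of a tile. It would cross its image under the rotation of that tile, which is impossible. ∎

Let $T_x$ be the graph whose vertices are the tangency points on $\partial x$ and whose edges are the corners of squares. We identify its vertices with the neighbours of $x$. A cycle in $T_x$ encloses finitely many tiles. If they have $n_1,\dots,n_r$ sides, its length is $2+\sum(n_i-2)$. Two adjacent tiles always include a $b$-gon, so
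$$\text{every cycle of length at most $b$ in $T_x$ bounds a single tile.}\tag{2}$$

Call a square *good* if $F$ agrees on its four vertices with some element of $H$. Otherwise call it *bad*.

**Proposition 10.** *Every square is good.*

*Proof.* We begin with an observation:
$$\text{if a side of a square contains no endpoint of a broken edge, the square is good.}\tag{3}$$
Indeed, on each of the four circular arcs facing that side, $F$ is given by a single element of $H$. Consecutive arcs bound a common horn, so the four elements coincide.

It follows that there are only finitely many bad squares. By (3) and Lemma 8, both sides of a bad square contain a disk from a fixed finite set. So one of its corners has diameter bounded below by a fixed positive number. Only finitely many corners are that large, and each belongs to finitely many 4-cycles.

Suppose bad squares exist. Choose a bad square $Q$ and a side $\Delta$ of it, with $\Delta$ minimal under inclusion. A square with a vertex in $\Delta$ has no vertex in the other side of $Q$. Its Jordan curve therefore lies in $\overline\Delta$, and one of its sides is properly contained in $\Delta$. Hence
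$$\text{every square with a vertex in $\Delta$ is good.}\tag{4}$$
We show that $Q$ is good, in three cases.

**Case 1: $a\ge3$ for one colour, say black.**

For black $x$, direct each edge of $T_x$ so that the $a$-gon lies on its left. The group $H$ preserves these directions. A directed closed walk splits into directed cycles. By (2), and because $a\nmid b$, a directed closed walk of length $a$ or $b$ goes once around a tile with that number of sides.

Let $x$ be a black vertex in $\Delta$. By (4), $F$ agrees with an element of $H$ on the two endpoints of each edge of $T_x$. So it preserves directed edges, and it maps the vertices of each tile onto those of a tile of the same size. An element of $H$ that agrees with $F$ on one edge of a tile thus agrees with it on all vertices of that tile.

Only the identity of $G_x$ fixes two cusps, so adjacent tiles give the same element. Hence $F$ agrees with a single element on all tangency points of $\partial x$, and so on $\partial x$. Thus $x$ has no broken edge.

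A white vertex in $\Delta$ can now have broken edges only to the two black vertices of $Q$. By Lemma 5(a) it has none. By (3), $Q$ is good.

**Case 2: $a=2$ for both colours, and some two vertices have at least three common neighbours.**

Say these two vertices are black. Their common neighbours span an ideal polygon in each of them. By (1), the sides of this polygon are corners of squares. Any diagonal is crossed by another diagonal, which is a corner of a 4-cycle, so no diagonal is a corner of a square. Hence the polygon is a tile. By transitivity, for every tile at a black vertex $x$, some black vertex $x''\ne x$ is adjacent to all vertices of the tile.

Write $Q=(x,y,x',y')$ with $x$ black. Consider the tile at $x$ that adjoins the corner of $Q$ and lies in $\Delta$. Its vertices include $y$, $y'$ and some $y''$ in $\Delta$. Let $x''$ be as above. If $x''=x'$, then $y''$ is a common neighbour of $x,x'$ in $\Delta$. Otherwise $x''$ is a common neighbour of $y,y'$, and it lies in $\Delta$ because it is adjacent to $y''$.

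Either way, some opposite vertices $w,w'$ of $Q$ have a common neighbour in $\Delta$. Since $Q$ is a square, we can list their common neighbours in cyclic order as $v_1,\dots,v_n$, where $n\ge3$, the vertices $v_1,v_n$ lie on $Q$, and the rest lie in $\Delta$.

By (1) and (4), for $1\le i<n$ the map $F$ agrees with some $h_i\in H$ on $(w,v_i,w',v_{i+1})$. Consecutive $h_i$ agree on three disks, so they are all equal by (P1). Hence $Q$ is good.

**Case 3: $a=2$ for both colours, and no two vertices have three common neighbours.**

Now every 4-cycle is a square, and it is determined by any one of its corners. By Lemma 9, a square is therefore good as soon as $F$ is injective on its vertices.

The squares through an edge $xy$ correspond bijectively to their corners at $x$, and also to their corners at $y$. Each family of corners is linearly ordered at the tangency point. The two orders agree, since the two remaining vertices of one such square lie in the same side of any other.

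Call two consecutive squares in this order *adjacent along $xy$*. Their corners bound a common tile at $x$ and a common tile at $y$. Both tiles lie in the side of either square that contains the remaining vertices of the other.

Let $w$ be a vertex in $\Delta$. By (4), $F$ maps the boundary of a tile at $w$ to a closed walk of length $b$ in $T_{F(w)}$. Since $b$ is odd, this walk contains a cycle. By (2), it goes once around a tile. So **$F$ maps tiles at $w$ bijectively to tiles**. In particular, $F$ preserves adjacency of squares along every edge with an endpoint in $\Delta$.

Let $x$ be any vertex of $Q$, and let $x'$ be the opposite vertex. Let $\tau\subset\Delta$ be the tile at $x$ adjoining the corner of $Q$. List its vertices in order as $y_0,\dots,y_{b-1}$, where $y_0,y_{b-1}$ lie on $Q$ and the rest lie in $\Delta$. For $1\le i\le b-1$, let
$$Q_i=(x,y_{i-1},w_i,y_i)$$
be the square whose corner at $x$ is the corresponding edge of $\tau$. Each $Q_i$ is good by (4). For $1\le i\le b-2$, the squares $F(Q_i)$ and $F(Q_{i+1})$ are adjacent along $F(xy_i)$.

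Fix $i$ with $2\le i\le b-2$. Then $y_{i-1}$ and $y_i$ lie in $\Delta$. So does $w_i$, because $w_i=x'$ would give $x,x'$ a third common neighbour. On the side containing $\tau$, the square $Q_i$ has four adjacent squares, one along each edge. Two of them are $Q_{i-1}$ and $Q_{i+1}$.

At each of the vertices $y_{i-1},w_i,y_i$, two of these four squares bound the same tile as $Q_i$. That tile is mapped to a tile, so the images of those two squares lie on the same side of $F(Q_i)$. Combining the three vertices, we see that $F(Q_{i-1})$ and $F(Q_{i+1})$ lie on the same side of $F(Q_i)$.

It follows that the corners of $F(Q_1),\dots,F(Q_{b-1})$ at $F(x)$ are $b-1$ successive edges of a single $b$-gon. Hence $F(y_0)\ne F(y_{b-1})$. Applying this to a vertex $x$ of each colour shows that $F$ is injective on $Q$. So $Q$ is good.

All three cases contradict the choice of $Q$. ∎

**Proof of Theorem A.** By Proposition 1, a counterexample would give a map $F$ as in Section 3. Let $Q$ be a square. By Proposition 10, $F^k(Q)$ is a square for every $k$. By Lemma 6, $F^k(Q)$ is the single edge $e_0$ for large $k$. This is a contradiction. ∎

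## 6. Proof of Theorem B

We construct a piecewise Möbius map on a limit set and straighten it to $f_n$. Put $\omega=e^{2\pi i/n}$.

**The group.** Let $r=\lambda-\lambda^{-1}$ and $m=\sqrt{1+r^2}$, where $\lambda>1$ is so close to 1 that $r<m\sin(\pi/n)$. Consider the five circles
$$A=\{|z|=1\},\quad B=\{|z|=\lambda\},\quad S=\{|z-m|=r\},\quad L_0=\widehat{\mathbb R},\quad L_1=e^{\pi i/n}\widehat{\mathbb R}.$$
Their planes bound a polyhedron in $\mathbb H^3$ whose boundary at infinity is the quadrilateral
$$P=\{1\le|z|\le\lambda,\ \ 0\le\arg z\le\pi/n,\ \ |z-m|\ge r\}.$$
The pairs $A,B$ and $S,L_1$ are disjoint. The dihedral angle is $\pi/n$ for $L_0,L_1$, it is $\pi/3$ for $B,S$, and it is $\pi/2$ for all other pairs.

By Poincaré's theorem, the five reflections generate a discrete group $W$. It is convex cocompact, since the polyhedron has no ideal vertex. Let $\Lambda$ be its limit set. This is also the limit set of the Kleinian group $W^+$, where the superscript denotes the orientation-preserving subgroup.

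The quadrilateral $P$ is a fundamental domain for $W$ on $\widehat{\mathbb C}\setminus\Lambda$. Let $U$ be the component containing $P$. Its stabilizer $W_U$ is generated by the reflections in $A,S,B,L_1$. This is a convex cocompact group isomorphic to the reflection group of a compact hyperbolic quadrilateral, so $W_U^+$ is quasi-Fuchsian. Hence all components are quasidisks, and $\Lambda$ is connected.

The component $U$ contains the ray $\arg z=\pi/n$ and is symmetric about it. It misses $L_0$, because the reflection in $L_0$ is not in $W_U$. So the components $U_j=\omega^jU$ lie in $n$ disjoint sectors, and $U_{-1}$ is the mirror image of $U_0$ in $L_0$. Since $n\ge3$, the set $\Lambda$ is not a Jordan curve. Put
$$Y=\big(\{|\arg z|\le\pi/n\}\cup\{0,\infty\}\big)\setminus(U_0\cup U_{-1}).$$
The compact sets $\omega^jY$ meet only at $0$ and $\infty$, and their union is the complement of $\bigcup_jU_j$.

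**The map outside the $U_j$.** Let $K$ be generated by the reflections in $A,S,B$. It preserves $U_0$, $U_{-1}$ and the upper half-plane. The Fuchsian group $K^+$ is the modular group with its cusp opened into a funnel. Its limit set is a Cantor set $X\subset[0,\infty]$, contained in $\partial U_0\cap\partial U_{-1}$.

Collapsing the gaps of $X$ monotonically semiconjugates $K^+$ to $\mathrm{PSL}_2(\mathbb Z)$. So the gaps can be labelled $I_q$, for $q\in\mathbb Q\cup\{\infty\}$. Here $I_\infty=(-\infty,0)$, and $z\mapsto\lambda^2z$ corresponds to $q\mapsto q+1$.

Let $\Sigma_\infty=\{|\arg z|\ge\pi/n\}\cup\{0,\infty\}$. Define the lens $\Sigma_q=k\Sigma_\infty$, where $k\in K^+$ and $kI_\infty=I_q$. A fundamental domain for $K$ on $\widehat{\mathbb C}\setminus X$ consists of $P$, its mirror image, and $\Sigma_\infty\cap\{1\le|z|\le\lambda\}$. The last piece is disjoint from $S$. Hence the lenses are pairwise disjoint, and
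$$Y=\Big(X\cup\bigcup_{q\in\mathbb Q}\Sigma_q\Big)\setminus(U_0\cup U_{-1}).$$

Let $s_q$ be the right endpoint of $I_q$. The points $s_{-1},s_0,s_1$ cut $Y$ into four compact pieces. On these pieces, in order from $0$ to $\infty$, define $F$ by the elements of $K^+$ corresponding to
$$q+1,\qquad -1-1/q,\qquad 1-1/q,\qquad q-1.$$
These formulas are the classical model of angle doubling given by Minkowski's question mark function.

The definitions agree at the cut points, where $s_{\pm1}\mapsto s_0\mapsto0$. Near $0$ we have $F(z)=\lambda^2z$, and near $\infty$ we have $F(z)=\lambda^{-2}z$. The map $F$ sends $Y\cap\Sigma_0$ bijectively onto $\Sigma_\infty\setminus(U_0\cup U_{-1})$, and it sends the rest of $Y$ into $Y$. Extend $F$ to $\bigcup_j\omega^jY$ by $F(\omega z)=\omega F(z)$.

**The map on $\partial U$.** On $\partial U\subset Y\cup\omega Y$, the map $F$ is continuous and piecewise in $W_U^+$. So it is a covering of $\partial U$. Its degree is 3, since the preimages of $0$ are $0$, $s_0$ and $\omega s_0$. We claim that it is quasisymmetrically conjugate to $z^3$ on the unit circle.

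The preimages of $\{0,\infty\}$ under $F^k$ cut $\partial U$ into $2\cdot3^k$ *arcs of level $k$*. Each is the union of three arcs of level $k+1$. The cut points on $\partial U$ are endpoints of arcs of level 2. So for $k\ge2$, the map $F^{k-2}$ takes each arc of level $k$ onto an arc of level 2 by a single element of $W_U^+$.

Let $g,g'$ be these elements for two adjacent arcs. Then $g'g^{-1}$ lies in a finite set independent of $k$. Indeed, it is trivial unless the orbit of the common endpoint meets a cut point. Within two further steps that orbit reaches $0$. From then on, $F$ acts on both arcs by the dilation $\lambda^2z$, which commutes with every element of $W_U^+$ fixing $0$.

Consequently, the triples of consecutive arcs of a common level fall into finitely many $W_U^+$-orbits. Conjugate $W_U^+$ quasiconformally to a Fuchsian group acting on the unit circle. The four endpoints $z_1,\dots,z_4$ of such a triple then have only finitely many possible cross-ratios. So, for a fixed $\delta>0$,
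$$|z_1-z_2|\,|z_3-z_4|\ge\delta\,|z_2-z_3|\,|z_1-z_4|.$$
For $k\ge2$ the triple omits an arc of level 2, so these chord lengths are comparable to the corresponding arc lengths. Thus each outer arc is at least a fixed multiple of the middle one. Hence adjacent arcs of the same level have uniformly comparable lengths.

It follows that the lengths tend to zero with the level. Matching the endpoints of level $k$, in order, with the $2\cdot3^k$-th roots of unity therefore defines a homeomorphism conjugating $F$ to $z^3$. It is quasisymmetric: two adjacent intervals of equal length on the standard circle each contain an arc of a suitable level, and are covered by boundedly many consecutive arcs of that level. This proves the claim.

**Straightening.** Extend the conjugacy to a quasiconformal map $\chi:U\to\mathbb D$. Put $F=\chi^{-1}\circ z^3\circ\chi$ on $U$, and extend $F$ to the other $U_j$ by rotation. The resulting map is continuous on the sphere and locally Möbius outside $\bigcup_j\overline{U_j}$. Since quasicircles are removable, $F$ is quasiregular.

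A generic point of $U_j$ has three preimages in $U_j$. It has one more in each lens $\omega^l\Sigma_0$ with $l\not\equiv j,j+1 \pmod n$, and no others. So $\deg F=n+1$.

Give $U$ the conformal structure pulled back by $\chi$, and give each $U_j$ its rotated copy. Pull these back to the iterated preimages of the $U_j$, and use the standard structure elsewhere. The new pullbacks are by conformal maps. So we obtain a conformal structure of bounded dilatation, invariant under $F$ and under rotation by $\omega$.

Let $\varphi$ straighten this structure, fix $0$ and $\infty$, and send $\chi^{-1}(0)$ to $1$. Then $f=\varphi F\varphi^{-1}$ is rational of degree $n+1$ and commutes with $z\mapsto\omega z$. It fixes each $n$-th root of unity with local degree 3. These account for all $2n$ critical points, so the fixed points $0$ and $\infty$ are not critical.

It follows that $f(z)=zR(z^n)$ with $R$ Möbius. The condition $f(z)=1+O((z-1)^3)$ determines the 2-jet of $R$ at 1, and hence determines $R$. The map $f_n$ satisfies this condition, so $f=f_n$.

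Finally, $\varphi(\Lambda)$ is closed, infinite and completely invariant, so it contains $J(f_n)$. All critical points of $f_n$ are fixed, so every Fatou orbit converges to a root of unity. These roots lie outside $\varphi(\Lambda)$. Hence $\varphi(\Lambda)=J(f_n)$. ∎
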